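# High moments of 2D directed polymers up to the collapse threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $q$-th moment of the partition function of the two-dimensional directed polymer in the sub-critical and quasi-critical regimes. Let $\theta_N$ be the logarithmic distance to criticality. Cosco and Nakajima proved a log-normal upper bound for $\binom q2\le\alpha\theta_N$, $\alpha<1$. We obtain two-sided asymptotics for $q$ of order $\theta_N$, where a Gross–Pitaevskii correction appears. In the quasi-critical regime, and in the sub-critical regime close enough to criticality, the moments become doubly exponential exactly at $q\sim a_c\theta_N$. Here $a_c\approx0.466$ comes from the sharp Ladyzhenskaya inequality. For sub-Gaussian weights, the log-normal range is exactly $q=o(\log N)$ throughout the sub-critical regime. For fixed $q$ we prove the quasi-critical limit conjectured by Cosco and Nakajima.

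## 1. Introduction

### 1.1. The model

The weights $\omega(n,x)$, $n\ge1$, $x\in\mathbb Z^2$, are i.i.d. Their law $\mu$ is centered, has unit variance and has all exponential moments. Put $\Lambda(u)=\log\mathbb E e^{u\omega}$. Let $S$ be the simple random walk on $\mathbb Z^2$, with expectation $\mathrm E_x$ when started at $x$, and let $p_n(x)=\mathrm P_0(S_n=x)$. For $\beta=\beta_N$, the partition functions are
$$
W_{m,m'}(x)=\mathrm E_x\Big[e^{\sum_{n=m}^{m'}(\beta\omega(n,S_n)-\Lambda(\beta))}\Big],\qquad W_N=W_{1,N}(0).
$$
We use the standard facts $p_{2n}(0)\le 1/(\pi n)$, $\max_x p_n(x)\le C/n$, and $R_N:=\sum_{n\le N}p_{2n}(0)=\pi^{-1}\log N+O(1)$.

If $\beta^2=\hat\beta^2/R_N$ with $\hat\beta<1$, then $W_N$ has a log-normal limit [CSZ]. The quasi-critical regime of [CCR] interpolates between this range and $\hat\beta=1$. In both regimes, Cosco and Nakajima [CN] bounded $\mathbb EW_N^q$ by a log-normal moment for slowly growing $q$. They asked how large $q$ can be, and whether the quasi-critical prefactor for fixed $q$ is $1$ (questions (3) and (2) of their final section). This paper addresses both questions.

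## 2. Results

Let $\sigma^2=e^{\Lambda(2\beta)-2\Lambda(\beta)}-1$. We always assume one of
$$
\beta^2=\hat\beta^2/R_N,\qquad\hat\beta\in(0,1),\tag{SC}
$$
$$
\sigma^2=R_N^{-1}(1-\vartheta_N/\log N),\qquad1\ll\vartheta_N\ll\log N.\tag{QC}
$$
Set
$$
\theta=\frac\pi{\sigma^2},\qquad\theta_n=\theta-\log n,\qquad\lambda_N^2=\log\frac\theta{\theta_N}.\tag{2.1}
$$
Under (SC), $\theta_N\sim\frac{1-\hat\beta^2}{\hat\beta^2}\log N$ and $\lambda_N^2\to\log\frac1{1-\hat\beta^2}$. Under (QC), $\theta_N\sim\vartheta_N$ and $\lambda_N^2=\log\frac{\log N}{\vartheta_N}+o(1)$. The proofs of the theorems use only that $\sigma\to0$ and $\theta_N\to\infty$.

We fix $K<\infty$ and consider integers $q\ge2$ such that
$$
\Lambda(u)\le Ku^2\qquad\text{for }0\le u\le q\beta.\tag{SG}
$$
For a suitable $K$, this holds for **every** $\mu$ when $q=O(\sqrt{\log N})$, which contains the whole range of [CN]. It holds for **every** $q$ when $\sup_{u>0}\Lambda(u)/u^2<\infty$. We call such $\mu$ *sub-Gaussian*.

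### 2.1. Moment asymptotics

Let $a_c$ be the largest constant such that
$$
4\pi a_c\|u\|_4^4\le\|u\|_2^2\|\nabla u\|_2^2\qquad\text{for all }u\in H^1(\mathbb R^2).\tag{2.2}
$$
Numerically, $8\pi a_c\approx11.70$ [W]. For $0\le a\le a_c$ define
$$
\mathcal E(a)=\sup_{\|u\|_2=1}\big\{4\pi a\|u\|_4^4-I(u)\big\},\qquad I(u)=\int_{\mathbb R^2}\Big(|\nabla u|^2+\frac{|y|^2}4u^2\Big)dy-1 .
$$
The function $\mathcal E$ is convex, and $a<\mathcal E(a)\le\min(1,a+Ca^2)$ for $a>0$; see Appendix A.2.

**Theorem 2.1.** *There are $\kappa,C>0$, depending only on $\mu$ and $K$, with the following property. Let $\alpha<a_c$ and let $N$ be large enough. For all $2\le q\le\min(\alpha\theta_N,\kappa\theta)$ satisfying* (SG),
$$
\Big|\log\mathbb EW_N^q-\binom q2\lambda_N^2\Big|\le\frac{Cq^3}{\theta_N}.\tag{2.3}
$$
*Moreover, for $1\le m\le m'\le N$ and $2\le q\le\min(\alpha\theta_{m'},\kappa\theta)$ satisfying* (SG),
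$$
\sup_{x_1,\dots,x_q}\log\mathbb E\prod_{i=1}^qW_{m,m'}(x_i)\le\binom q2\log\frac{\theta_m}{\theta_{m'}}+\frac{Cq^3}{\theta_{m'}}.\tag{2.4}
$$

The next theorem identifies the correction and shows that $a_c$ is sharp.

**Theorem 2.2.** *Let $q=q_N\to\infty$ satisfy* (SG) *and $q\le\kappa\theta$.*

*(i) If $\limsup q/\theta_N<a_c$, then*
$$
\log\mathbb EW_N^q=\binom q2\lambda_N^2+\frac{q^2}2\int_{q/\theta}^{q/\theta_N}\frac{\mathcal E(a)-a}{a^2}\,da+o(q^2).
$$

*(ii) If $\liminf q/\theta_N>a_c$, then*
$$
\log\mathbb EW_N^q=\binom q2\lambda_N^2+\exp\Big(\frac q{a_c}-\theta_N+o(q)\Big).
$$

The range $q\le\kappa\theta$ contains the threshold $a_c\theta_N$ in all of (QC). It also contains it in (SC) when $1-\hat\beta^2<\kappa/a_c$. Neither this condition nor (SG) can simply be dropped; see Section 8.

**Corollary 2.3.** *(a) Under* (QC), *for every $\mu$ and fixed $q$, we have $\mathbb EW_N^q\sim(\log N/\vartheta_N)^{\binom q2}$.*

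*(b) Let $\mu$ be sub-Gaussian, and consider the assertion that $\log\mathbb EW_N^q\sim\binom q2\lambda_N^2$ uniformly in $2\le q\le q_N$.*

- *Under* (SC), *it holds if and only if $q_N=o(\log N)$.*
- *Under* (QC), *it holds if $\limsup q_N/\vartheta_N<a_c$. It fails if $\liminf q_N/\vartheta_N>a_c$ and $\vartheta_N\gg\log\log\log N$.*

### 2.2. Large and moderate deviations

**Corollary 2.4.** *Let $\mu$ be sub-Gaussian and $x_N/\lambda_N\to\infty$. Under* (SC) *assume $x_N=o(\log N)$. Under* (QC) *assume $\limsup x_N/(\lambda_N\vartheta_N)<a_c$. Then*
$$
x_N^{-2}\log\mathbb P(\log W_N\ge\lambda_Nx_N)\to-\tfrac12 .
$$

### 2.3. Moment formula

Let $\varphi:\{0,\dots,q\}\to\mathbb R$ satisfy $\varphi(0)=\varphi(1)=0$. Put
$$
\psi(x_1,\dots,x_q)=\sum_x\varphi(\#\{i:x_i=x\}),\qquad Z(\varphi)=\mathrm E_0^{\otimes q}\Big[e^{\sum_{n\le N}\psi(S_n^1,\dots,S_n^q)}\Big].
$$
Then $\mathbb EW_N^q=Z(\varphi_\mu)$, where $\varphi_\mu(p)=\Lambda(p\beta)-p\Lambda(\beta)$.

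To any $\varphi$ with $\varphi(2)>0$ we attach $\sigma^2=e^{\varphi(2)}-1$, the quantities (2.1), and the pairwise interaction $\varphi_0(p)=\varphi(2)\binom p2$. We call $\varphi$ *admissible*, with constant $K'$, if
$$
\varphi(p)\le\min\Big\{\varphi_0(p)+K'\sigma^3\binom p3,\ K'\sigma^2\binom p2\Big\}\qquad(p\le q).\tag{2.5}
$$

### 2.4. Comparison with related works

Bounded sub-critical moments were obtained in [LZ, CZ1]. Growing moments with $q^2=O(\log N)$ were studied in [CZ1, CZ2] for Gaussian weights. The closest work is [CN]. It gives the upper bound $\binom q2\lambda_N^2(1+o(1))+O(1)$ on $\log\mathbb EW_N^q$ for $\binom q2\le\alpha\theta_N$, $\alpha<1$. To our knowledge this range has not been extended, and it is the one used in the recent paper [CNZ]. Theorem 2.1 replaces $\sqrt{\theta_N}$ by $\theta_N$.

For Gaussian weights, Liu and Xie [LX] proved $\mathbb EW_N^q\ge(\mathbb EW_N^2)^{\binom q2}$. They also determined each fixed moment of the small-ball mass of the critical stochastic heat flow up to constants. Much faster growth for $q$ above a large multiple of $\log N$ is proved in [CZ2], again for Gaussian weights.

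Doubly exponential growth of the moments of the critical stochastic heat flow was established in [GN], with a near-matching upper bound in [LW]. Frank and Seiringer [FS] proved that the binding energy of $q$ planar bosons with point interaction is $e^{q/a_c+o(q)}$, as predicted by Rajeev and by Hammer and Son. Theorem 2.2(ii) is the polymer counterpart of their theorem. It does not follow from [FS], where the zero-range limit is taken before $q\to\infty$.

Several tools are borrowed. The three-term decomposition in Section 4 goes back to [DFT]. The Cauchy–Schwarz reduction of its last term to a smoothed interaction appears in [FS]. In place of their energy localization and de Finetti input, we use Lévy-Leblond's device of freezing particles [LL], in the spirit of [Le]. Lemma 6.1 is a weighted form of Sidorenko's inequality for complete graphs and doubly nonnegative kernels [S].

### 2.5. Description of the proof and structure of the paper

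We do not expand in diagrams. In Section 3 we measure the tilted law of the $q$ walks in a weighted $\ell^2$ norm. Each time step then becomes an eigenvalue problem for $q$ particles in a discrete harmonic trap. Section 4 bounds the number of colliding pairs by the energy of this system. Section 5 exponentiates that bound and controls multiple collisions.

Section 6 proves lower bounds for $\varphi_0$. Section 7 transfers them to general weights by applying the *upper* bound to $2\varphi_0-\varphi_\mu$. Section 8 discusses the hypotheses, and Appendix A contains the one-particle estimates.

Inequalities between operators are meant as quadratic forms. Constants $c,C$ are universal in Sections 3 and 4, and may depend on $K'$ afterwards.

## 3. Reduction to a static problem

After a rotation by $45^\circ$, $S_n$ is described by two independent $\mathrm{Bin}(n,\frac12)$ variables. We therefore identify its range with $\Omega=\Omega_n=\{0,\dots,n\}^2$. For $X\in\Omega_n^q$ let
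$$
f_n(X)=p_n^{\otimes q}(X)^{-1/2}\,\mathrm E_0^{\otimes q}\big[e^{\sum_{m\le n}\psi(S_m^1,\dots,S_m^q)};\ (S_n^1,\dots,S_n^q)=X\big].
$$
By Cauchy–Schwarz, $Z(\varphi)\le\|f_N\|$, the norm being that of $\ell^2$. Also $\|f_0\|=1$ and $f_n=e^\psi(J\otimes J)^{\otimes q}f_{n-1}$. Here $J$ is the $(n+1)\times n$ matrix with nonzero entries
$$
J(k,k)=\sqrt{\tfrac{n-k}{2n}},\qquad J(k,k-1)=\sqrt{\tfrac k{2n}}.
$$

The matrix $L=1-JJ^*$ is tridiagonal. Its diagonal entries are $\frac12$, and its off-diagonal entries are $-c_k$, where $c_k=\frac1{2n}\sqrt{(n-k)(k+1)}$. Thus $-L$ is the symmetrized generator of the Ehrenfest chain, which counts the ones among $n$ bits flipping independently at rate $\frac1{2n}$. The eigenvalues of $L$ are $0,\frac1n,\dots,1$.

On $\ell^2(\Omega)$ and $\ell^2(\Omega^q)$ define
$$
t=L\otimes1+1\otimes L,\qquad h=t+\tfrac1n,\qquad k_s=e^{-sh},\qquad T=\sum_{i=1}^qt_i .
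$$
We write $t_i,h_i,k_s^{(i)}$ for the operators acting on particle $i$. The kernel of $t$ is spanned by $\sqrt{p_n}$, and its spectral gap is $1/n$.

**Lemma 3.1.** *Let $g_n$ be the least real number such that $e^{2\psi}\le e^{T+g_n}$ on $\ell^2(\Omega_n^q)$. Then $\log Z(\varphi)\le\frac12\sum_{n\le N}g_n$. If the interaction acts only at times in $[m,m']$, the sum may be restricted to these times.*

*Proof.* Since $0\le L\le1$, we have $(JJ^*\otimes JJ^*)^{\otimes q}\le e^{-T}$. Hence
$$
\|e^\psi(J\otimes J)^{\otimes q}\|^2\le\|e^\psi e^{-T}e^\psi\|=\|e^{-T/2}e^{2\psi}e^{-T/2}\|\le e^{g_n}.
$$
Steps without interaction are contractions. ∎

The following estimates, uniform in $n$, are proved in Appendix A.1.

**Lemma 3.2.** *(a) The matrix $k_s$ is symmetric, with nonnegative entries and row sums at most $1$. Moreover,*
$$
\max_{x,y}k_s(x,y)\le\min\Big\{1,\frac1{\pi s}\Big(1+\frac C{s\wedge n}\Big)\Big\}\le\frac C{1+s}.
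$$

*(b) $\|k_s\phi\|_\infty^2\le Cs^{-1/2}\langle\phi,h^{1/2}\phi\rangle$.*

*(c) $\mathbf 1_{x_1=x_2}\le Cn\,h_1h_2$ and $\mathbf 1_{x_1=x_2=x_3}\le C(h_1h_2h_3)^{5/9}$.*

*(d) For $\|\phi\|=1$ and $r>0$, we have $\|k_r(\phi^2)\|^2\le C\langle\phi,h\phi\rangle$. Given $a\in(0,a_c)$ and $\varepsilon>0$, there is $r_0$ such that, for $n,r\ge r_0$ and $\|\phi\|=1$,*
$$
\pi a\|k_r(\phi^2)\|^2\le\langle\phi,t\phi\rangle+\frac{\mathcal E(a)+\varepsilon}n .
$$

## 4. Form bounds for pairwise collisions

For a pair $e=\{i,j\}$, let $\tau_e$ be the restriction of a function to $\{x_i=x_j\}$. Then $V=\sum_e\tau_e^*\tau_e$ is multiplication by the number of colliding pairs.

**Proposition 4.1.** *There is a universal $C_0$ such that the following hold for $n\ge1$ and $q\ge2$.*

*(i) If $z\ge2q/n$, then $2\pi V\le(\log_+\frac1z+C_0q)(T+z)$.*

*(ii) If $z>0$, then $2\pi V\le\big(\log n+C_0q+\frac{q(q-1)}{nz}\big)(T+z)$.*

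*(iii) Let $a\in(0,a_c)$ and $\varepsilon\in(0,1)$. If $n\ge q\ge q_0(a,\varepsilon)$ and $z\ge(\mathcal E(a)+2\varepsilon)q/n$, then*
$$
2\pi V\le\max\Big\{\log_+\frac1z+(1+2\varepsilon)\frac qa,\ C_0q\Big\}(T+z).
$$

### 4.1. Smoothed collisions

In this subsection there are $p$ particles, with $2\le p\le q$, and $H=\sum_{i\le p}h_i$. Set $k_s^e=k_s^{(i)}k_s^{(j)}$ and $V_s=\sum_ek_s^e\tau_e^*\tau_ek_s^e$. Define
$$
\Xi(u)=q^{3/4}\big(u^{3/2}+\mathbf 1_{u\ge q^{-4}}\big)+q^2u^{1/2}\mathbf 1_{u<q^{-4}} .
$$
For each $\delta>0$,
$$
\int_0^\infty\Xi(u)e^{-\delta u}\frac{du}u\le C_\delta\,q^{3/4}\log q.\tag{4.1}
$$

**Lemma 4.2.** *Let $s>0$, $r=q^{1/4}s$, $A>0$ and $\nu\le1/n$. Suppose that $\pi\|k_r(\phi^2)\|^2\le A\langle\phi,(h-\nu)\phi\rangle$ for all unit vectors $\phi$. Then, for $\varepsilon\in(0,1]$,*
$$
2\pi V_s\le(1+\varepsilon)Aq(H-p\nu)+\frac C{\varepsilon s}\,\Xi(sH).
$$

*Proof.* We first bound $V_r$. Cauchy–Schwarz and Lemma 3.2(a) give $V_r\le\mathcal W:=\sum_{i<j}k_{2r}(x_i,x_j)$.

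Fix $i$, freeze the other coordinates, and put $\rho=\frac1{p-1}\sum_{j\ne i}\delta_{x_j}$. Since $2\langle k_r(\phi^2),k_r\rho\rangle-\|k_r\rho\|^2\le\|k_r(\phi^2)\|^2$, the hypothesis gives the operator inequality
$$
2\pi(k_{2r}\rho)(x_i)-\pi\langle\rho,k_{2r}\rho\rangle\le A(h_i-\nu).
$$
Summing over $i$ gives
$$
\frac{4\pi\mathcal W}{p-1}-\frac{2\pi(p-2)\mathcal W}{(p-1)^2}-\frac Cr\le A(H-p\nu).
$$
Consequently,
$$
2\pi V_r\le Aq(H-p\nu)+Cq^{3/4}/s.\tag{4.2}
$$

Next we compare $V_s$ with $V_r$. Write
$$
k_s^e-k_r^e=k_s^e(1-k_{r-s}^{(i)})+k_s^ek_{r-s}^{(i)}(1-k_{r-s}^{(j)}).
$$
Apply Lemma 3.2(b) in the variable $x_j$ to the first term, and in $x_i$ to the second. Since $(1-k_{r-s})^2\le rh$ and $\sum_jh_j^{1/2}\le(qH)^{1/2}$,
$$
\sum_e\|\tau_e(k_s^e-k_r^e)f\|^2\le\frac{Cr}{\sqrt s}\sum_{i\ne j}\langle f,h_ih_j^{1/2}f\rangle\le\frac{Cq^{3/4}}s\langle f,(sH)^{3/2}f\rangle.\tag{4.3}
$$
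Lemma 3.2(b) also gives
$$
V_s\le Cq^2s^{-1}(sH)^{1/2}.\tag{4.4}
$$
Split $f=f'+f''$ with $f'=\mathbf 1_{sH\ge q^{-4}}f$. Use (4.2) and (4.3) for $f'$, and (4.4) for $f''$. The triangle inequality for $\|V_s^{1/2}f\|$ and the bound $(x+y)^2\le(1+\varepsilon)x^2+2y^2/\varepsilon$ finish the proof. ∎

### 4.2. Proof of Proposition 4.1(i) and (iii)

By duality, $V\le M(T+z)$ is equivalent to the following bound for all families $(\xi_e)$:
$$
\sum_{e,e'}\int_0^\infty Q_s(e,e')\,ds\le M\sum_e\|\xi_e\|^2,\qquad Q_s(e,e')=\langle\tau_e^*\xi_e,e^{-s(T+z)}\tau_{e'}^*\xi_{e'}\rangle .
$$
We write $\xi_e(x;\cdot)$, where $x$ is the common position of the pair and the dot stands for the other particles. Set
$$
H_e=\sum_{i\notin e}h_i,\qquad X_e=H_e+z-\frac qn=\sum_{i\notin e}t_i+z-\frac2n,\qquad\eta_e=e^{-sX_e/2}\xi_e .
$$
In case (iii) we may assume $\varepsilon q\ge2$. In both cases,
$$
X_e\ge z/2\ge1/n,\qquad X_e\ge\delta H_e,
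$$
with $\delta=1$ in case (i) and $\delta=\varepsilon$ in case (iii).

*Equal pairs.* By the Schur test,
$$
Q_s(e,e)=\sum_{x,y}k_s(x,y)^2\langle\eta_e(x;\cdot),\eta_e(y;\cdot)\rangle\le\max_xk_{2s}(x,x)\,\|\eta_e\|^2 .
$$
Lemma 3.2(a) and $X_e\ge1/n$ then give
$$
2\pi\int_0^\infty Q_s(e,e)\,ds\le\big\langle\xi_e,(\log_+X_e^{-1}+C)\xi_e\big\rangle.\tag{4.5}
$$

*Pairs sharing one particle.* For $e=\{1,2\}$ and $e'=\{1,3\}$,
$$
Q_s(e,e')=\sum_{x,y}k_s(x,y)\big\langle(k^{(3)}_{s/2}\eta_e)(x;y,\cdot),(k^{(2)}_{s/2}\eta_{e'})(y;x,\cdot)\big\rangle .
$$
Bound each scalar product by half the sum of the squared norms. By Lemma 3.2(a) and (b),
$$
Q_s(e,e')\le Cs^{-1/2}\big(\langle\eta_e,h_3^{1/2}\eta_e\rangle+\langle\eta_{e'},h_2^{1/2}\eta_{e'}\rangle\big).
$$
After summation and integration, all such terms contribute at most
$$
C\sqrt q\sum_e\langle\xi_e,(H_e/X_e)^{1/2}\xi_e\rangle\le C_\delta\sqrt q\sum_e\|\xi_e\|^2.\tag{4.6}
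$$

*Disjoint pairs.* Here
$$
Q_s(e,e')=\sum_{x,y}\big\langle(k_{s/2}^{e'}\eta_e)(x;y,y,\cdot),(k_{s/2}^e\eta_{e'})(y;x,x,\cdot)\big\rangle .
$$
The same bound on scalar products shows that these terms sum to at most $\sum_e\langle\eta_e,V_{s/2}\eta_e\rangle$. In this expression $V_{s/2}$ acts on the $q-2$ particles outside $e$.

By Lemma 3.2(d), Lemma 4.2 always applies with $A=C$ and $\nu=0$. In case (i), integration in $s$ and (4.1) bound the disjoint terms by $Cq\sum_e\|\xi_e\|^2$. Together with (4.5) and (4.6), this proves (i).

In case (iii), let $s_0=2r_0q^{-1/4}$. For $s<s_0$ we keep the preceding choice. For $s\ge s_0$ we take $A=1/a$ and $\nu=(1-\mathcal E(a)-\varepsilon)/n$, for which $H_e-(q-2)\nu\le X_e$. Altogether, $2\pi\sum_{e,e'}\int Q_s\,ds\le\sum_e\langle\xi_e,F_e\xi_e\rangle$, where
$$
F_e=\log_+X_e^{-1}+(1+\varepsilon)\frac qa\,e^{-s_0X_e}+Cq\,\frac{H_e}{X_e}\big(1-e^{-s_0X_e}\big)+o(q)
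$$
and $C$ is universal. This is a function of $X_e$, and $H_e\le X_e+1$.

On the part of the spectrum where $X_e\le1$, the third term is at most $2Cqs_0=o(q)$. Where $X_e>1$, the logarithm vanishes, and the next two terms sum to at most $\max\{(1+\varepsilon)q/a,\,2Cq\}$. This proves (iii). ∎

### 4.3. Proof of Proposition 4.1(ii)

Let $\Pi$ be the projection on $\sqrt{p_n}$. The spectral gap and Lemma 3.2(c) give, for $e=\{i,j\}$,
$$
\|\tau_e\Pi_i\Pi_jf\|^2\le\frac{\|f\|^2}{\pi n},\qquad\|\tau_e\Pi_i\Pi_j^\perp f\|^2\le C\langle f,t_jf\rangle,\qquad\|\tau_e\Pi_i^\perp\Pi_j^\perp f\|^2\le Cn\langle f,t_it_jf\rangle .
$$
Put $z_1=2q/n$. Summing over $e$ and using the triangle inequality,
$$
\|V^{1/2}f\|\le\Big(\frac{q(q-1)}{2\pi n}\Big)^{1/2}\|f\|+C\sqrt q\,\langle f,(T+T^2/z_1)f\rangle^{1/2}.
$$
By Cauchy–Schwarz,
$$
2\pi V\le\Big(\frac{q(q-1)}{nz}+Cq\Big)(z+T+T^2/z_1).
$$
The resolvent identity gives
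$$
(T+z)^{-1}\le(T+z_1)^{-1}+(z+T+T^2/z_1)^{-1}.
$$
Multiply on both sides by $V^{1/2}$ and take norms. Part (i) bounds the first term, and the preceding estimate bounds the second. ∎

## 5. Multiple collisions and the upper bounds

In this section $\varphi$ is admissible and $2\le q\le\kappa\theta$. The constant $\kappa=\kappa(K')\le a_c/4$ is chosen small. In particular, $\sigma^2q\le\pi\kappa$.

Let $U$ be the number of triples of particles on a common site. Let $\mathcal M_k$ be the number of sets of $k$ disjoint colliding pairs, so that $\mathcal M_0=1$ and $\mathcal M_1=V$.

### 5.1. Exponentiating a form bound

The exponential is not operator monotone. The next lemma replaces that property.

**Lemma 5.1.** *If $V\le A_j(T+z_j)$ with $A_j,z_j\ge0$ for $j=1,\dots,k$, then $k!\,\mathcal M_k\le\prod_jA_j(T+z_j)$.*

*Proof.* Each hypothesis passes to any subset $B$ of the particles:
$$
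\sum_{e\subset B}\tau_e^*\tau_e\le A_j\Big(\sum_{i\in B}t_i+z_j\Big).
$$
To see this, put the other particles in the state $\sqrt{p_n}$ and discard their collisions.

Now $k!\mathcal M_k$ is the sum of $\prod_j\tau_{e_j}^*\tau_{e_j}$ over disjoint $e_1,\dots,e_k$. We replace the factors one at a time. At step $j$, fix all other factors. They are nonnegative scalars or nonnegative operators acting on disjoint sets of particles. Apply the displayed inequality to the sum over $e_j$, with $B$ the set of unused particles.

After $k$ steps we obtain those terms in the expansion of $\prod_jA_j(T+z_j)$ in which no particle index is repeated. The remaining terms are nonnegative. ∎

**Lemma 5.2.** *Let $n_0=q^2/\kappa$. There is $C_1=C_1(K')$ such that the following hold if $\kappa$ is small enough.*

*(a) For $n\le n_0$, we have $g_n\le q^2/(\kappa\theta n)$.*

*(b) If $n>n_0$, $z>0$ and $2\pi V\le(\theta-C_1\sqrt q)(T+z)$, then $g_n\le z+C\sigma^3q^3n^{-5/3}$.*

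*Proof.* The constants $C$ in this proof do not depend on $\kappa$.

We begin with pointwise bounds. Let $F(\zeta)=\sum_k\zeta^k\mathcal M_k$. At most $2kq$ pairs meet a given set of $k$ pairs, so
$$
V\mathcal M_k\le(k+1)\mathcal M_{k+1}+2kq\mathcal M_k .
$$
Thus $VF\le(1+2q\zeta)F'$, and $F(\zeta)\ge e^{\zeta V/2}$ when $0\le2q\zeta\le1$. Take $\zeta=4K'\sigma^2$. Then (2.5) gives
$$
e^{2\psi}\le e^{\zeta V/2}\le F(\zeta).\tag{5.1}
$$

If $\zeta V\ge8$, then $1+\zeta V\le\frac12F(\zeta)$, so $e^{2\psi}\le2\sum_{k\ge2}\zeta^k\mathcal M_k$. If $\zeta V<8$, apply $e^y\le1+y+Cy^2$ to $y=2\max(\psi,0)\le4$, and use (2.5) and $V^2=V+6U+2\mathcal M_2$. In both cases,
$$
e^{2\psi}\le1+(2\sigma^2+C\sigma^4)V+C\sigma^3U+\sum_{k\ge2}(C\sigma^2)^k\mathcal M_k.\tag{5.2}
$$

(a) Take $z=q^2/(\kappa\theta n)$. We have $\log n_0\le C\kappa\log(1/\kappa)\,\theta$. Hence Proposition 4.1(ii) gives $\zeta V\le T+z$ for small $\kappa$. By (5.1) and Lemma 5.1, $e^{2\psi}\le e^{T+z}$.

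(b) Put $Y=T+z$. The hypothesis reads $2\sigma^2V\le(1-C_1\sqrt q/\theta)Y$. We also have
$$
\sigma^2V\le\delta_\kappa(T+\sigma^2),\qquad\text{where }\delta_\kappa\to0\text{ as }\kappa\to0 .
$$
If $\sigma^2\ge2q/n$, this follows from Proposition 4.1(i). Otherwise it follows from Proposition 4.1(ii), because then $\log n\le\log(2q/\sigma^2)$ and $q^2/n\le\kappa$.

Apply Lemma 5.1, using the first inequality once and the second $k-1$ times. For small $\kappa$,
$$
\sum_{k\ge2}(C\sigma^2)^k\mathcal M_k\le CY\sum_{k\ge2}\frac{(C\delta_\kappa)^{k-1}(Y+\sigma^2)^{k-1}}{k!}\le\tfrac12(e^Y-1-Y)+C\sigma^2Y .
$$
By Lemma 3.2(c) and concavity,
$$
U\le C\Big(\sum_ih_i^{5/9}\Big)^3\le Cq^{4/3}(T+q/n)^{5/3}.
$$
Young's inequality then gives
$$
C\sigma^3U\le\tfrac14Y^2+C\sigma^9q^4Y+C\sigma^3q^3n^{-5/3}.
$$
Here $\sigma^9q^4\le C\sqrt q/\theta$ and $\frac14Y^2\le\frac12(e^Y-1-Y)$.

Insert these bounds in (5.2). For $C_1$ large enough we obtain $e^{2\psi}\le e^Y+C\sigma^3q^3n^{-5/3}$. Since $Y\ge0$, the claim follows. ∎

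### 5.2. Summing over time

Decrease $\kappa$ so that $C_0q\le\theta-C_1\sqrt q$, and keep it fixed from now on.

**Proposition 5.3.** *For admissible $\varphi$, the upper bounds of Theorems 2.1 and 2.2 hold for $\log Z(\varphi)$. The bound in (2.4) holds when the interaction is restricted to $[m,m']$. If $q\le c\theta_N$, the upper bound in (2.3) holds for every $N\ge1$.*

*Proof.* Let $a_n=q/\theta_n$ and
$$
\Delta_n=\frac{q^2}{\kappa\theta n}\mathbf 1_{n\le n_0}+C\sigma^3q^3n^{-5/3}.
$$
Then $\sum_n\Delta_n\le C(q^2\theta^{-1}\log q+\sigma^3q^3)$. This is $O(q^3/\theta)$, and it is $o(q^2)$ when $q\to\infty$.

We prove three bounds on $g_n$. By Lemma 5.2(a), we need only consider $n>n_0$, where Lemma 5.2(b) applies.

First let $q\le c\theta_n$, with $c$ small. Use Proposition 4.1(ii) with $z=\frac{q(q-1)}{n(\theta_n-(C_0+C_1)q)}$. This gives
$$
g_n\le\frac{q(q-1)}{n\theta_n}+\frac{Cq^3}{n\theta_n^2}+\Delta_n.\tag{5.3}
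$$

Next fix $0<\delta<\alpha<a_c$, and let $a_n\in[\delta,\alpha]$. Given a small $\varepsilon$, choose $a$ from a fixed finite subset of $(0,a_c)$ with $1+3\varepsilon\le a/a_n\le1+4\varepsilon$. Take $z=(\mathcal E(a)+2\varepsilon)q/n$. For large $q$,
$$
\log_+\frac1z+(1+2\varepsilon)\frac qa\le\log n+\frac{1+2\varepsilon}{1+3\varepsilon}\,\theta_n\le\theta-C_1\sqrt q .
$$
Proposition 4.1(iii) and the continuity of $\mathcal E$ give, uniformly in these $n$ as $q\to\infty$,
$$
g_n\le\frac qn\big(\mathcal E(a_n)+o(1)\big)+\Delta_n=\frac{q(q-1)}{n\theta_n}+\frac qn\big(\mathcal E(a_n)-a_n+o(1)\big)+\Delta_n.\tag{5.4}
$$

Finally fix $\alpha\in(a_c/2,a_c)$, and let $\theta_n\le q/\alpha$. Choose $a<a_c$ and $\varepsilon<\frac12$ with $(1+2\varepsilon)/a<1/\alpha$. Use Proposition 4.1(iii) with $z=2qe^{q/\alpha-\theta}\ge2q/n$. For large $q$,
$$
g_n\le2qe^{q/\alpha-\theta}+\Delta_n.\tag{5.5}
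$$

We now apply Lemma 3.1. Comparison with integrals gives, for $\theta_{m'}\ge2$,
$$
\sum_{n=m}^{m'}\frac1{n\theta_n}\le\log\frac{\theta_m}{\theta_{m'}}+\frac1{\theta_{m'}},\qquad\sum_{n\le m'}\frac1{n\theta_n^2}\le\frac2{\theta_{m'}} .
$$

*Theorem 2.1.* If $a_n\ge c$ and $n\le N$, then $q\ge c\theta_N$ is large. Since $\mathcal E\le1$, (5.4) extends (5.3) to all $n\le N$ with $a_n\le\alpha$, with a larger $C$. Summing (5.3) gives the claims.

*Theorem 2.2(i).* Use (5.3) where $a_n<\delta$. The second terms there sum to $O(\delta q^2)$. Use (5.4) for the other $n$, over which $\sum1/n\le q/\delta+1$. The change of variables $dn/n=q\,da/a^2$ produces the integral in the statement. Then let $\delta\to0$.

*Theorem 2.2(ii).* The times with $a_n\le\alpha$ contribute at most $\binom q2\lambda_N^2+Cq^2$. By (5.5), the others contribute at most $qe^{q/\alpha-\theta_N}+o(q^2)$. Let $\alpha\uparrow a_c$. ∎

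## 6. Lower bounds for the pairwise interaction

### 6.1. A dual inequality

Identify a path $S$ with its graph in $\{1,\dots,N\}\times\mathbb Z^2$. A *test function* is a finite sum
$$
d(S)=\sum_Ac(A)\mathbf 1_{A\subset S},\qquad c(A)\ge0,\quad c(\emptyset)>0,
$$
over space-time sets $A$. To this representation we attach $\|d\|_*^2=\sum_Ac(A)^2\sigma^{-2|A|}$. This quantity is multiplicative for products of test functions on disjoint time intervals.

**Lemma 6.1.** *For every test function, $Z(\varphi_0)\ge\mathrm E_0[d^{q-1}]^q\,\|d\|_*^{-q(q-1)}$.*

*Proof.* We have $Z(\varphi_0)=\mathrm E_0^{\otimes q}\prod_{i<j}\mathcal K(S^i,S^j)$, where
$$
\mathcal K(S,S')=(1+\sigma^2)^{|S\cap S'|}=\sum_A\sigma^{2|A|}\mathbf 1_{A\subset S}\mathbf 1_{A\subset S'} .
$$
For any finite positive measure $\mathfrak m$ on paths, Cauchy–Schwarz gives $\mathfrak m(d)^2\le\|d\|_*^2\,\mathfrak m^{\otimes2}(\mathcal K)$. Therefore the kernel
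$$
\tilde{\mathcal K}(S,S')=\frac{\|d\|_*^2\,\mathcal K(S,S')}{d(S)d(S')}
$$
satisfies $\mathfrak m^{\otimes2}(\tilde{\mathcal K})\ge|\mathfrak m|^2$ for every $\mathfrak m$, where $|\mathfrak m|$ is the total mass.

We claim that $\mathfrak m^{\otimes q}\big(\prod_{i<j}\tilde{\mathcal K}(S^i,S^j)\big)\ge|\mathfrak m|^q$ for every $\mathfrak m$. Argue by induction on $q$. Fix $S^1$ and apply the case $q-1$ to the measure $\tilde{\mathcal K}(S^1,\cdot)\mathfrak m$. This gives the lower bound $\int\mathfrak m(\tilde{\mathcal K}(S^1,\cdot))^{q-1}\mathfrak m(dS^1)$, which is at least $|\mathfrak m|^q$ by Jensen's inequality.

The lemma is the case $\mathfrak m=d^{q-1}\mathrm P_0$. ∎

Let $D_\ell$ be the test function on the times $\{1,\dots,\ell\}$ with $c(A)=\sigma^{2|A|}\mathrm P_0(A\subset S)$. Put $b_\ell=\mathrm E_0D_\ell=\|D_\ell\|_*^2$, which is increasing in $\ell$.

**Lemma 6.2.** *If $\theta_\ell$ is large enough, then $b_\ell=\frac\theta{\theta_\ell}(1+O(\theta_\ell^{-1}))$ and $\operatorname{Var}(D_\ell/b_\ell)\le C/\theta_\ell$. Moreover, for all $q\ge2$,*
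$$
\log Z(\varphi_0)\ge\binom q2\log b_N\ge\binom q2\lambda_N^2-\frac{Cq^2}{\theta_N}.\tag{6.1}
$$

*Proof.* Let $x=\sigma^2R_\ell$, so that $\theta(1-x)=\theta_\ell+O(1)$. Let $\iota_1,\iota_2,\dots$ be i.i.d. with law $p_{2n}(0)/R_\ell$ on $\{1,\dots,\ell\}$. Then
$$
b_\ell=\sum_{k\ge0}x^k\,\mathrm P(\iota_1+\dots+\iota_k\le\ell).
$$
By Markov's inequality, this probability is at least $1-k/(\pi R_\ell)$. Hence $1-\frac1{\theta(1-x)}\le(1-x)b_\ell\le1$, which is the first claim.

Lemma 6.1 with $d=D_N$ and Jensen's inequality give (6.1). Its first inequality is also contained in [LX].

For the variance, take $q=3$ and $N=\ell$ in Lemma 6.1 and Proposition 5.3. They give $\mathrm E_0[D_\ell^2]^3\,b_\ell^{-3}\le b_\ell^3e^{C/\theta_\ell}$. ∎

### 6.2. Block test functions

Let $w\ge0$ be continuous and compactly supported on $[0,1]\times\mathbb R^2$. To a block of times $(m,m+\ell]$ we attach the test function
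$$
d(S)=1+\frac1{q\ell b_\ell}\sum_{j=1}^\ell w\Big(\frac j\ell,\sqrt{\tfrac2\ell}\,S_{m+j}\Big)D_{\ell-j}(S_{m+j+\cdot}-S_{m+j}).
$$
Given radii $\varrho,\varrho'>0$, the *gain* of the block is
$$
\Gamma=\log\inf_x\mathrm E\Big[d^{q-1};\ |S_{m+\ell}|<\varrho'\sqrt{\ell/2}\ \Big|\ S_m=x\Big]-\frac{q-1}2\log\|d\|_*^2 .
$$
The infimum is over sites $x$ with the parity of $m$ and $|x|<\varrho\sqrt{\ell/2}$.

**Lemma 6.3.** *Fix $w,\varrho,\varrho'$. Let $q,\ell\to\infty$ with $q/\theta_\ell\to a\in(0,\infty)$, and let $m$ be arbitrary. Then, with $B$ a standard planar Brownian motion,*
$$
\liminf\Gamma\ge\log\inf_{|y|\le\varrho}\mathrm E_y\Big[e^{\int_0^1w(s,B_s)ds};\ |B_1|<\varrho'\Big]-\frac1{8\pi a}\iint w^2 .
$$

*Proof.* Classify the nonempty sets $A$ by their earliest point $(m+j,x)$. Summing over sites $x$ with the parity of $m+j$,
$$
\|d\|_*^2-1=\sum_{j,x}\frac{w(j/\ell,\sqrt{2/\ell}\,x)^2\,b_{\ell-j}}{q^2\ell^2b_\ell^2\sigma^2}\le\frac{1+o(1)}{4q^2\sigma^2b_\ell}\iint w^2=\frac{1+o(1)}{4\pi aq}\iint w^2 .
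$$

By Lemma 6.2, $\mathrm E|D_{\ell-j}/b_\ell-1|\to0$ uniformly in $j\le(1-\delta)\ell$, for every $\delta>0$. This expectation is always at most $2$. Thus replacing each $D_{\ell-j}$ by $b_\ell$ changes $q(d-1)$ by $o(1)$ in $L^1$.

If the rescaled starting points converge to $y$, Donsker's theorem now gives
$$
\big(d^{q-1},\sqrt{2/\ell}\,S_{m+\ell}\big)\Rightarrow\big(e^{\int_0^1w(s,B_s)ds},B_1\big),\qquad B_0=y .
$$
Fatou's lemma, applied along subsequences of minimizing starting points, completes the proof. ∎

Consider consecutive blocks in $(N_0,N]$, the first starting at $N_0\to\infty$. Suppose that the final ball of each block is the initial ball of the next, and that the first ball has radius of order $\sqrt{N_0}$. Apply Lemma 6.1 to the product of $D_{N_0}$ and the block test functions. Since $D_{N_0}/b_{N_0}\to1$ in probability, the Markov property gives
$$
\log Z(\varphi_0)\ge\binom q2\log b_{N_0}+q\sum_{\text{blocks}}\Gamma-o(q^2).\tag{6.2}
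$$

We also need a standard Feynman–Kac bound. Let $u\ge0$ be smooth, supported in $\{|y|<R\}$, with $\|u\|_2=1$. Let $v\ge0$ be continuous with compact support. Let $Y$ be either of the following processes:

- the Ornstein–Uhlenbeck process with generator $\frac12(\Delta-y\cdot\nabla)$, in which case $I_Y(u)=I(u)$;
- Brownian motion, in which case $I_Y(u)=\|\nabla u\|_2^2$.

Then, for $r\ge1$,
$$
\log\inf_{|y|\le R}\mathrm E_y\Big[e^{\int_0^rv(Y_s)ds};\ |Y_r|<R\Big]\ge r\Big(\int vu^2-\tfrac12I_Y(u)\Big)-C(u,v,R).\tag{6.3}
$$
Indeed, let $\mathcal L$ be the generator, $\rho$ its reversible density, and $f=u/\sqrt\rho$. The spectral theorem and Jensen's inequality give
$$
\langle f,e^{(r-1)(\mathcal L+v)}f\rangle_\rho\ge\exp\Big((r-1)\Big(\int vu^2-\tfrac12I_Y(u)\Big)\Big).
$$
The function $f$ is bounded and supported in the ball. The transition density at time $1$ is bounded below between points of the ball. This yields (6.3).

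### 6.3. Conclusion

**Proposition 6.4.** *The lower bounds of Theorem 2.2 hold for $\log Z(\varphi_0)$.*

*Proof.* (i) Pass to a subsequence along which $q/\theta\to a_-$ and $q/\theta_N\to a_+$. The integrand in the theorem is bounded, so (6.1) suffices if $a_-=a_+$.

Otherwise fix $a'\in(a_-,a_+)$ and $\varepsilon>0$. Set $N_0=\lfloor e^{\theta-q/a'}\rfloor$ and $N_k=M^kN_0$, for a large fixed integer $M$. We use the blocks $(N_k,N_{k+1}]$ with $N_{k+1}\le N$. With $s_*=1/(M-1)$, take
$$
w(s,y)=\frac1{s+s_*}\,v\Big(\frac y{\sqrt{s+s_*}}\Big),\qquad\varrho=R\sqrt{s_*},\qquad\varrho'=R\sqrt{1+s_*}.
$$
The ball at time $N_k$ then has radius $R\sqrt{N_k/2}$. As a function of $\log(s+s_*)$, the process $B_s/\sqrt{s+s_*}$ is the Ornstein–Uhlenbeck process above. By (6.3), the bound of Lemma 6.3 is at least
$$
\log M\Big(\int vu^2-\frac12I(u)-\frac1{8\pi a}\int v^2\Big)-C(u,v,R).
$$
For $v=4\pi au^2$, the bracket equals $\frac12(4\pi a\|u\|_4^4-I(u))$.

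By density and compactness, finitely many pairs $(u,v)$, with a common $R$, suffice to make the bracket exceed $\frac12\mathcal E(a)-\varepsilon$ for every $a\in[a'/2,(a_++a_c)/2]$. So for $M$ large and then $N$ large, we can arrange that every block has gain at least $(\frac12\mathcal E(a_{N_k})-2\varepsilon)\log M$. The uniformity in $k$ holds because Lemma 6.3 allows arbitrary sequences.

Since $a_{N_{k+1}}-a_{N_k}\sim a_{N_k}^2q^{-1}\log M$, (6.2) gives
$$
\log Z(\varphi_0)\ge\binom q2\log b_{N_0}+\frac{q^2}2\int_{a'}^{a_+}\frac{\mathcal E(a)-4\varepsilon}{a^2}\,da-o(q^2).
$$
By Lemma 6.2, $\log b_{N_0}=\lambda_N^2-\log(a_+/a')+o(1)$. Let $\varepsilon\to0$ and then $a'\downarrow a_-$.

(ii) Fix $a$ with $a_c<a<\liminf q/\theta_N$. By the definition of $a_c$, there is $u$ as above with $4\pi a\|u\|_4^4>\|\nabla u\|_2^2$. Take
$$
v=4\pi au^2,\qquad w(s,y)=Mv(\sqrt My),\qquad\varrho=\varrho'=R/\sqrt M .
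$$
Use $N_0=\ell=\lfloor e^{\theta-q/a}\rfloor$ and $\lfloor N/\ell\rfloor-1$ blocks of length $\ell$. By Brownian scaling and (6.3), the bound of Lemma 6.3 is at least
$$
\tfrac M2\big(4\pi a\|u\|_4^4-\|\nabla u\|_2^2\big)-C(u,v,R).
$$
This exceeds $2$ for large $M$. Also $\log b_\ell\ge\lambda_N^2-C\log q$. Hence (6.2) gives, for large $N$,
$$
\log Z(\varphi_0)\ge\binom q2\lambda_N^2+e^{q/a-\theta_N}-Cq^2\log q .
$$
Let $a\downarrow a_c$. ∎

## 7. Proof of the main results

### 7.1. Proofs of Theorems 2.1 and 2.2

For large $N$ we have $\beta\asymp\sigma$. For $p\le q$,
$$
0\le\varphi_\mu(p)\le C\sigma^2\binom p2,\qquad|\varphi_\mu(p)-\varphi_0(p)|\le C\sigma^3\binom p3,\tag{7.1}
$$
with $C=C(\mu,K)$. The first bound follows from Jensen's inequality and (SG). The second is trivial for $p\le2$. For $p\ge3$ and $p\beta\le1$, it follows from $\Lambda(u)=u^2/2+O(u^3)$. For $p\beta>1$, it follows from the first bound.

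For $0\le\eta\le\frac14$, set
$$
\varphi'=(1-\eta)\varphi_0,\qquad\varphi''=2\varphi'-\varphi_\mu .
$$
By (7.1), the functions $\varphi_\mu,\varphi',\varphi''$ are admissible, each relative to its own $\sigma$, with a common constant $K'(\mu,K)$. This determines $\kappa$.

Proposition 5.3 now gives all the upper bounds. For (2.4), Hölder's inequality first reduces the claim to $x_1=\dots=x_q=0$.

For the lower bounds, Cauchy–Schwarz gives
$$
\log Z(\varphi_\mu)\ge2\log Z(\varphi')-\log Z(\varphi'').\tag{7.2}
$$
With $\eta=0$, the three interactions have the same $\sigma$. Bound $Z(\varphi')$ from below by (6.1) or Proposition 6.4, and bound $Z(\varphi'')$ from above by Proposition 5.3. This proves (2.3) and Theorem 2.2(i).

For Theorem 2.2(ii), take $\eta=\varepsilon q/\theta$ with $\varepsilon>0$ small. Since $\theta=\pi/\varphi(2)+O(1)$, the parameters $\theta',\theta''$ of $\varphi',\varphi''$ satisfy, for large $N$,
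$$
\theta\le\theta'\le\theta''-\varepsilon q/2,\qquad\theta''\le\theta+3\varepsilon q .
$$
Both interactions are therefore still in case (ii). Their values of $\lambda_N^2$ differ from the original one by $O(\log q)$. Propositions 5.3 and 6.4 and (7.2) give
$$
\log Z(\varphi_\mu)-\binom q2\lambda_N^2\ge2e^{q/a_c-\theta_N'+o(q)}-e^{q/a_c-\theta_N''+o(q)}-Cq^2\log q\ge e^{q/a_c-\theta_N-4\varepsilon q}
$$
for large $N$. Let $\varepsilon\to0$. ∎

### 7.2. Proofs of Corollaries 2.3 and 2.4

Corollary 2.3(a) and the positive assertions in (b) follow from (2.3).

Under (SC), suppose $q_N\ne o(\log N)$. Along a subsequence, choose $q\le q_N$ with $q\sim\delta\log N$ and $\delta>0$ small. Since $\mathcal E(a)>a$, the integral in Theorem 2.2(i) has a positive limit, while $\lambda_N$ stays bounded. So the assertion fails.

Under (QC), choose $q\le q_N$ with $q\sim a\vartheta_N$ and $a>a_c$. The last term in Theorem 2.2(ii) is at least $e^{c\vartheta_N}$. This dominates $q^2\lambda_N^2$ when $\vartheta_N\gg\log\log\log N$.

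For Corollary 2.4, let $Y_N=\log W_N/(\lambda_Nx_N)$. By (2.3) and the monotonicity of $L^p$ norms,
$$
x_N^{-2}\log\mathbb Ee^{ux_N^2Y_N}\to u^2/2
$$
for all $u$ near $1$. Markov's inequality at $u=1$ gives the upper bound.

For the lower bound, tilt $\mathbb P$ by $e^{ux_N^2Y_N}$ with $u=1+\varepsilon$. Under the tilted law, Chernoff's bound gives $Y_N\to u$ in probability. Hence
$$
\liminf x_N^{-2}\log\mathbb P(1\le Y_N\le1+2\varepsilon)\ge u^2/2-u(1+2\varepsilon).
$$
Let $\varepsilon\to0$. ∎

## 8. Discussion and open questions

1. **A tail condition is necessary.** Forcing all walks onto one path gives $\mathbb EW_N^q\ge(4^{-q}e^{\varphi_\mu(q)})^N$. Among laws with all exponential moments, $\Lambda$ can grow arbitrarily fast. So for any sequence $q\gg\sqrt{\log N}$, some such law has $\log\mathbb EW_N^q\ge N$ along a subsequence.

2. **The constant $\kappa$ must depend on the law.** Take the sub-Gaussian law $\mu=(1-s^{-2})\delta_0+s^{-2}\mathcal N(0,s^2)$ and $q\sim\kappa'\theta$, for any given $\kappa'>0$. Then $\varphi_\mu(q)\sim\pi s^2\kappa'q/2$. For large $s$, the same bound gives $\log\mathbb EW_N^q\ge N$. Thus, at fixed $\hat\beta<1$, no threshold is common to all sub-Gaussian laws.

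3. **Gaussian weights far from criticality.** When $1-\hat\beta^2\ge\kappa/a_c$, our results determine the log-normal range and the correction for $q\le\kappa\theta$. They do not locate the collapse threshold. Whether it equals $a_c\theta_N$ for Gaussian weights and every $\hat\beta<1$ remains open. The window $q=a_c\theta_N+o(\theta_N)$ is also open.

## Appendix A. Some technical lemmas

### A.1. Proof of Lemma 3.2

(a) Since $c_k\le\frac{n+1}{4n}$, the matrix $h$ has nonnegative row sums. Its off-diagonal entries are nonpositive. Hence $k_s$ is sub-Markov. It is also positive definite, so its largest entry lies on the diagonal.

A diagonal entry of $e^{-sL}$ is a return probability of the Ehrenfest chain. At time $s$, this chain is a sum of $n$ independent Bernoulli variables, with total variance $v=\frac n4(1-e^{-2s/n})$. Its characteristic function at $u$ therefore has modulus at most $e^{-v(1-\cos u)}$. Fourier inversion gives
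$$
k_s(x,x)\le e^{-s/n}\Big(\frac1{2\pi}\int_{-\pi}^\pi e^{-v(1-\cos u)}du\Big)^2\le\frac{e^{-s/n}}{2\pi v}\Big(1+\frac Cv\Big).
$$
Now use $e^{s/n}v=\frac n2\sinh\frac sn\ge\frac s2$ and $v\ge c(s\wedge n)$.

(b) By Cauchy–Schwarz, $|k_s\phi(x)|^2\le(h^{-1/2}k_{2s})(x,x)\langle\phi,h^{1/2}\phi\rangle$. By (a),
$$
(h^{-1/2}k_{2s})(x,x)\le C\int_0^\infty\frac{u^{-1/2}}{2s+u}\,du\le Cs^{-1/2}.
$$

(c) Let $G$ be positive definite with nonnegative entries. The inequality $\mathbf 1_{x_1=\dots=x_m}\le A\,(G^{-1})^{\otimes m}$ is equivalent to the matrix $(G(x,y)^m)_{x,y}$ having norm at most $A$. By the Schur test, it holds with $A=\max_x\|G(x,\cdot)\|_m^m$.

For $G=h^{-1}$ and $m=2$, use $k_s(x,x)\le e^{-s/(2n)}k_{s/2}(x,x)$ to get
$$
\|G(x,\cdot)\|_2^2=\int_0^\infty s\,k_s(x,x)\,ds\le Cn .
$$
For $G=h^{-5/9}$ and $m=3$, part (a) gives $\|k_s(x,\cdot)\|_3\le C(1+s)^{-2/3}$. Hence
$$
\|G(x,\cdot)\|_3\le C\int_0^\infty s^{-4/9}(1+s)^{-2/3}\,ds\le C .
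$$

(d) Replacing $\phi$ by $|\phi|$ does not increase $\mathcal D:=\langle\phi,h\phi\rangle\in[\frac1n,3]$. So assume $\phi\ge0$, and extend it by zero to $\mathbb Z^2$. Then
$$
\mathcal D=\frac{n+1}{4n}\sum_{\{x,x'\}}(\phi(x)-\phi(x'))^2+2\sum_{\{x,x'\}\subset\Omega}\Big(\frac{n+1}{4n}-c_k\Big)\phi(x)\phi(x').\tag{A.1}
$$
The sums run over nearest-neighbour edges, and $k,k+1$ are the values of the coordinate that changes along the edge. From $\sqrt{1-x}\le1-x/2$ we get
$$
\frac{n+1}{4n}-c_k\ge\frac{(k+\frac12-\frac n2)^2}{2n(n+1)}.\tag{A.2}
$$

Let $\tilde\phi$ be the piecewise linear interpolation of $\phi$, with each unit square cut into two triangles. Then $\|\nabla\tilde\phi\|_2^2=\sum(\phi(x)-\phi(x'))^2\le4\mathcal D$. Comparison with the piecewise constant interpolation gives
$$
\big|\|\tilde\phi\|_{L^p}-\|\phi\|_{\ell^p}\big|\le C\sqrt{\mathcal D}\qquad(p=2,4).
$$
By (2.2), it follows that $\|\phi\|_4^4\le C\mathcal D$, and that
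$$
\pi a_c\|\phi\|_4^4\le(1+o(1))\mathcal D\qquad\text{as }\mathcal D\to0.\tag{A.3}
$$
Since $\|k_r(\phi^2)\|^2\le\|\phi\|_4^4$, the first claim follows.

Suppose the second claim fails along a sequence with $n,r\to\infty$. Part (a) gives $\|k_r(\phi^2)\|^2\le C/r$, so $\mathcal D\to0$. The failure also gives
$$
\pi an\|\phi\|_4^4>n\mathcal D-1+\mathcal E(a)+\varepsilon.\tag{A.4}
$$
As $a<a_c$, (A.3) and (A.4) show that $n\mathcal D$ is bounded.

Put $u_n(y)=\frac{\sqrt n}2\tilde\phi\big((\frac n2,\frac n2)+\frac{\sqrt n}2y\big)$. Then $\|u_n\|_2\to1$ and $n\|\phi\|_4^4=4\|u_n\|_4^4+o(1)$. For each fixed $R$, (A.1) and (A.2) give
$$
n\mathcal D\ge\int|\nabla u_n|^2+\frac14\int(|y|^2\wedge R)\,u_n^2-o(1).
$$
Here we truncated the potential at level $R$ and then replaced $\phi(x)\phi(x')$ by $\phi(x)^2$, at a cost $O(R\sqrt{\mathcal D})$.

Thus $(u_n)$ is bounded in $H^1$ and tight in $L^2$. A subsequence converges weakly in $H^1$, and strongly in $L^2$ and $L^4$, to some $u$ with $\|u\|_2=1$ and $I(u)\le\liminf n\mathcal D-1$. Then (A.4) gives $4\pi a\|u\|_4^4-I(u)\ge\mathcal E(a)+\varepsilon$, a contradiction. ∎

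### A.2. Properties of $\mathcal E$

As a supremum of affine functions, $\mathcal E$ is convex. By (2.2), $\mathcal E\le1$ on $[0,a_c]$. So $\mathcal E$ is continuous on $(0,a_c)$.

The function $u_0=(2\pi)^{-1/2}e^{-|y|^2/4}$ minimizes $I$, with $I(u_0)=0$ and $4\pi\|u_0\|_4^4=1$. It is not a critical point of $\|u\|_4^4$ on the unit sphere of $L^2$. Hence $\mathcal E(a)>a$ for $a>0$.

For the upper bound, let $u^\perp$ be the component of a unit vector $u$ orthogonal to $u_0$. The second eigenvalue of $-\Delta+|y|^2/4$ is $2$, so
$$
I:=I(u)\ge\max\big(\|u^\perp\|_2^2,\tfrac12\|\nabla u^\perp\|_2^2\big).
$$
By (2.2), $\|u^\perp\|_4^4\le C\min(I,I^2)$. Therefore $4\pi\|u\|_4^4\le1+C\sqrt I+CI$. Maximizing $a(1+C\sqrt I+CI)-I$ over $I\ge0$ gives $\mathcal E(a)\le a+Ca^2$ for small $a$. The bound $\mathcal E\le1$ covers the remaining $a$.
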